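# Only the protected channels survive: spectrum and transport of disordered topological edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a continuum Schrödinger operator describing an edge between two-dimensional insulators, with a random potential of arbitrary strength along the whole edge. Let $\nu$ be the net number of clean edge modes. Under an explicit condition that the disorder couples these modes, we prove that the absolutely continuous spectrum in the bulk gap has multiplicity exactly $|\nu|$. If $\nu=0$, the edge is Anderson localized. If $\nu\ne0$, all extended states move in one direction, with velocity $\nu/(2\pi\rho(E))$, where $\rho$ is their density of states. For locally complete disorder and $\nu\ne0$ there is no singular spectrum. As a corollary, we obtain localization at all energies for the continuum Anderson model on a strip.

## 1. Introduction

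Fefferman, Lee-Thorp and Weinstein [FLW1] constructed protected domain-wall states in one dimension as a model for edge states of two-dimensional media. They were motivated by the prediction, going back to Halperin [Ha], that protected edge states travel in one direction and are not backscattered by imperfections. The two-dimensional versions of their construction [FLW2, DW] require periodicity along the edge.

For an edge that is disordered along its whole length, the expected picture is this. If the clean edge has $n_+$ right-moving and $n_-$ left-moving modes, exactly $|n_+-n_-|$ channels survive, and they propagate ballistically. If $n_+=n_-$, everything localizes. We prove this for the Schrödinger equation in two dimensions, without reduction to an effective model.

### 1.1. Previous results

* The edge conductance is quantized and equals a difference of bulk Chern numbers [KRS, EG, Dr]. This alone does not determine the spectral type.
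* For the Landau Hamiltonian with weak disorder, positive commutator estimates give purely absolutely continuous (a.c.) edge spectrum [DP, FGW].
* Without weak disorder, a nonzero index forces an a.c. component [BW, DSZ]. Becker and Yang [BY] prove that its multiplicity is *at least* the modulus of the index, even in a mobility gap. They point out that their theorem neither gives equality nor excludes singular spectrum.
* The full channel count is known for effective one-dimensional random Dirac and transfer-matrix models with finitely many channels [SS, LSS].
* For the continuum Anderson model on a strip, localization at all energies is posed as a problem in [BS, Bo]. For continuum waveguides it has been proved near the bottom of the spectrum; see [ACNT] and its references. Lattice strips are treated in [KLS].
* For almost periodic operators on the line, an asymptotic velocity is known to exist in special classes; see [GK, DMY].

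### 1.2. The model

Let $Y\subset\mathbb R$ be an open interval, bounded or not. Write $(x,y)$ for points of $\mathcal O=\mathbb R\times Y$, and $\chi_n$ for the indicator of $[n,n+1)\times Y$. The clean operator on $L^2(\mathcal O)$ is
$$H_0=\Pi^2+q_0,\qquad \Pi=(\Pi_1,\Pi_2)=-i\nabla-A,$$
with Dirichlet conditions if there is a boundary. Here $A\in C^\infty(\mathbb R^2;\mathbb R^2)$, $q_0$ is real and bounded, and both are $1$-periodic in $x$.

Let $H_0(k)$, $k\in\mathbb R/2\pi\mathbb Z$, be the Floquet fibres. A **bulk gap** is an open interval $\Delta$ disjoint from the essential spectrum of every $H_0(k)$. Examples are:

* a common gap of two periodic media joined by a domain wall along a rational direction;
* a gap between Landau levels, on a half-plane;
* $\Delta=\mathbb R$, when $Y$ is bounded.

In $\Delta$, the spectrum of $H_0(k)$ consists of analytic eigenvalue branches. Outside a discrete set, each $E\in\Delta$ is *regular*, meaning that the branches cross it transversally. The crossings give finitely many edge modes $\varphi_a$, with
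$$H_0\varphi_a=E\varphi_a,\qquad \varphi_a(x+1,y)=e^{ik_a(E)}\varphi_a(x,y).$$
Let $\mathcal M(E)$ be their span, and put
$$\nu=\sum_a\operatorname{sgn}k_a'(E).$$
This is the spectral flow of $H_0(k)-E$, so it does not depend on $E\in\Delta$. The bulk–edge correspondence identifies it with a difference of Chern numbers, but we will not need that fact.

The disordered operator is
$$H_\omega=H_0+\sum_{n\in\mathbb Z}\sum_j\omega_{n,j}u_{n,j},\qquad u_{n,j}(x,y)=u_j(x-n,y).$$
We assume the following throughout.

* There are finitely or countably many real functions $u_1,u_2,\dots$, possibly just one. They vanish outside a bounded open rectangle $D\subset\mathcal O$, and $\sum_j\|u_j\|_\infty<\infty$.
* We have $u_1\ge0$, and $u_1>0$ on some disc.
* The $\omega_{n,j}$ are independent. The law of $\omega_{n,j}$ depends only on $j$, is absolutely continuous, and has support in $[-1,1]$ containing $0$.

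The $u_j$ may be arbitrarily small or large. Our main hypothesis says that the disorder mixes the clean modes.

**(M)** For a.e. $E\in\Delta$ there is no pair of nonzero $\varphi,\psi\in\mathcal M(E)$ with $\int u_{n,j}\bar\varphi\psi=0$ for all $n,j$. If $A=0$, only pairs with $\varphi=\bar\psi$ need be excluded.

One conclusion requires the stronger hypothesis of local completeness.

**(C)** There is a disc $D_0\subset D$ such that any $h\in L^1(D)$ with $\int u_jh=0$ for all $j$ vanishes on $D_0$.

For example, (C) holds if the span of the $u_j$ contains a uniformly dense subset of $C_c(D_0)$.

### 1.3. Results

Let $P_{\rm ac}$ be the a.c. projection of $H_\omega$. Define $\rho$ by
$$\mathbb E\operatorname{Tr}\big(\chi_01_S(H_\omega)P_{\rm ac}\chi_0\big)=\int_S\rho(E)\,dE,\qquad S\subset\Delta .$$

**Theorem 1.** *Assume (M). Almost surely, $H=H_\omega$ has the following properties.*

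**(a)** *Its a.c. spectrum has multiplicity exactly $|\nu|$ at a.e. $E\in\Delta$.*

**(b)** *If $\nu=0$, its spectrum in $\Delta$ is pure point, and for each eigenfunction $\psi$ with eigenvalue in $\Delta$, $\|\chi_n\psi\|$ decays exponentially in $|n|$.*

**(c)** *If $\nu\ne0$, then for every a.c. state $\psi$ with energy in $\Delta$ and every bounded continuous $g$,*
$$\lim_{t\to\pm\infty}e^{itH}g(x/t)e^{-itH}\psi=g(v(H))\psi,\qquad v(E)=\frac{\nu}{2\pi\rho(E)} .$$
*Here $0<\rho<\infty$ a.e.*

**(d)** *If $\nu\ne0$ and (C) holds, the spectrum in $\Delta$ is purely a.c. Thus (c) applies to every state with energy in $\Delta$, and $\rho$ is the full density of states per unit length.*

**Proposition 2.** *Each of the following implies (M).*

1. *Condition (C).*
2. *For a.e. $E$, the numbers $k_a'(E)$ are distinct and $\int u_1\bar\varphi_a\varphi_b\neq0$ for all $a\ne b$.*
3. *$A=0$, and for a.e. $E$ the $k_a'(E)$ are distinct and $\int u_1\varphi_a^2\ne0$ for all $a$.*

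In particular, (M) is automatic if there is a single clean mode. The integrals are locally analytic in $E$, so their nonvanishing is a generic condition on one impurity profile $u_1$.

For a time-reversal invariant valley Hall edge with a bulk gap and one pair of modes $\varphi,\bar\varphi$, condition 3 reads $\int u_1\varphi^2\ne0$ for a.e. $E$. Such an edge is then localized by arbitrarily weak disorder.

**Corollary 3 (continuum strip).** *Let $H_\omega=-\nabla^2+\sum_n\omega_nu(x-n,y)$ on $\mathbb R\times(0,\ell)$, with Dirichlet conditions. Let $u\ge0$ be bounded, of bounded support, and positive on some disc. Let the $\omega_n$ be i.i.d., with an absolutely continuous law whose support is compact and contains $0$. Then almost surely the entire spectrum is pure point, with exponentially decaying eigenfunctions.*

These results rest on a theorem that needs no independence. By an *ergodic interface* we mean a measurable family $H_\omega=(-i\nabla-A_\omega)^2+q_\omega$ on $\mathcal O$, with $A_\omega$ smooth and $q_\omega$ uniformly bounded, such that
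$$(A,q)_{T\omega}(x,y)=(A,q)_\omega(x+1,y)$$
for an invertible ergodic transformation $T$.

**Theorem 4.** *Let $H=H_\omega$ be an ergodic interface, $I$ a bounded open interval, and $P=1_I(H)$. Assume $\mathbb E\operatorname{Tr}(\chi_0P\chi_0)<\infty$, and put $\mathcal H_{\rm ac}=\operatorname{Ran}PP_{\rm ac}$.*

**(i)** *Almost surely there is a bounded, self-adjoint, injective operator $V$ on $\mathcal H_{\rm ac}$, commuting with $H$, such that*
$$e^{itH}g(x/t)e^{-itH}\psi\to g(V)\psi\qquad\text{both as }t\to+\infty\text{ and as }t\to-\infty, \tag{1}$$
*for all $\psi\in\mathcal H_{\rm ac}$ and all bounded continuous $g$.*

**(ii)** *If $\mathcal H_{\rm ac}=\{0\}$ almost surely, then for a.e. $(\omega,E)$ with $E\in I$, and every $m$,*
$$\limsup_{|n|\to\infty}|n|^{-1}\log\|\chi_n(H-E-i0)^{-1}\chi_m\|<0 .$$

Part (i) applies to almost every phase of an irrational edge in a bulk gap; see the remark ending §3. Taking $Y$ bounded and $q_\omega$ independent of $y$, it also covers every bounded ergodic potential on the line.

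We do not treat singular laws such as Bernoulli, or mobility gaps. We prove (d) only under (C).

### 1.4. Method

The key point is that the two limits in (1) coincide. Hence the scattering operator of a local change of $\omega$ commutes with $V$. To first order, no impurity can couple states of different velocities. Condition (M) then leaves one velocity at each energy, and the quantized conductance counts the channels.

This is a version of Kotani theory [Ko, KS] without transfer matrices. We also adapt several earlier ideas: time-averaged currents [AK, Ka], limits of translates [LS], finite-volume decay criteria [ASFH], and the use of spectral averaging to control singular spectrum [SW, JL].

## 2. Standard tools

Let $H=\Pi^2+q$ with $q$ bounded, and let $\mathcal Q$ be its form domain. Write
$$G(z)=(H-z)^{-1},\qquad \psi_t=e^{-itH}\psi,\qquad \tilde\chi_n=\chi_{n-1}+\chi_n+\chi_{n+1}.$$
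Inner products are antilinear in the first variable, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm. For an a.c. vector $\psi$, let $\mu_\psi(E)$ be its spectral density. Call a function $\psi$ *admissible* if $\theta(x)\psi\in\mathcal Q$ for all $\theta\in C_c^\infty(\mathbb R)$. Constants below are uniform when $\|q\|_\infty$ is bounded.

**(T1)** *Diamagnetic and Combes–Thomas bounds.* For a bounded set $D'$ and $z$ in a bounded set,
$$\|1_{D'}G(z)\|_2\le \frac{C|D'|^{1/2}}{|\operatorname{Im}z|},\qquad \|\chi_mG(z)\chi_n\|\le \frac{C}{|\operatorname{Im}z|}e^{-c|\operatorname{Im}z||m-n|}.$$

**(T2)** *Caccioppoli's inequality.* For admissible $\psi$,
$$\|\chi_n\Pi\psi\|\le C(\|\tilde\chi_n\psi\|+\|\tilde\chi_n\Pi^2\psi\|).$$

**(T3)** *Unique continuation* [Hö, §17.2]. Local solutions of $H\psi=E\psi$ are continuous. On a connected open set, a solution vanishing on a ball vanishes identically. The same holds for $H-\partial_s^2$, in one more variable.

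**(T4)** *Boundary values* [AENSS, §1.3]. If $B_1,B_2$ are Hilbert–Schmidt, then $B_1G(E+i0)B_2$ exists in Hilbert–Schmidt norm for a.e. $E$. Its norm exceeds $\lambda$ on a set of measure at most $C\|B_1\|_2\|B_2\|_2/\lambda$. Hence, for bounded $I$,
$$\int_I\|B_1G(E+i0)B_2\|_2^{1/2}\,dE\le C_I\big(\|B_1\|_2\|B_2\|_2\big)^{1/2}.$$
By (T1) and the resolvent identity, $1_DG(E+i0)1_D$ exists in norm and is compact for a.e. $E$.

**(T5)** *Kuroda–Birman theorem* [RS, Theorem XI.9]. If $H'-H$ is a bounded potential of bounded support, then the wave operators $\Omega_\pm=\text{s-lim}_{t\to\pm\infty}e^{itH'}e^{-itH}P_{\rm ac}$ exist and are complete. The required trace-class condition follows from (T1).

**(T6)** *Spectral averaging* [CH]. If $u\geq0$ is bounded and $|S|=0$, then $u^{1/2}1_S(H+\lambda u)=0$ for a.e. $\lambda$.

**(T7)** *Rosenblum's estimate* [RS, §XI.3]. For an a.c. vector $\psi$,
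$$\int_{\mathbb R}\|B\psi_t\|^2dt\le2\pi\|\mu_\psi\|_\infty\|B\|_2^2 .$$

**(T8)** *Continuity equation.* For bounded Lipschitz $\theta(x)$ and $\psi\in\mathcal Q$,
$$\tfrac{d}{dt}\langle\psi_t,\theta\psi_t\rangle=2\operatorname{Re}\langle\theta'\psi_t,\Pi_1\psi_t\rangle .$$
If also $x\psi\in L^2$, then $e^{itH}x\psi_t=x\psi+\int_0^te^{isH}2\Pi_1\psi_s\,ds$.

We also use de la Vallée Poussin's theorem: the singular spectral measure of $f$ gives no weight to energies where $\langle f,G(E+i0)f\rangle$ exists and is finite.

**Lemma 5.** *Let $R$ be an orthogonal projection commuting with $H$. If $1_OR=0$ for a nonempty open set $O\subset\mathcal O$, then $R=0$.*

*Proof.* Take $\psi\in\operatorname{Ran}R$ with bounded spectral support. The function $\cosh(s\sqrt H)\psi$ is annihilated by $H-\partial_s^2$ and vanishes on $O\times\mathbb R$. By (T3), $\psi=0$. ∎

Combining this with (T6) gives
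$$|S|=0\quad\Longrightarrow\quad 1_S(H+\lambda u_1)=0\ \text{ for a.e. }\lambda. \tag{2}$$

## 3. The asymptotic velocity: proof of Theorem 4(i)

Call a uniformly bounded measurable family $B=(B_\omega)$ *covariant* if $B_{T\omega}=\tau B_\omega\tau^{-1}$, where $\tau\psi(x,y)=\psi(x+1,y)$. Put
$$\langle B,B'\rangle_*=\mathbb E\operatorname{Tr}\big((B\chi_0)^*B'\chi_0\big),\qquad \|B\|_*^2=\langle B,B\rangle_* .$$
By stationarity,
$$\|B\|_*^2=\sum_n\mathbb E\|\chi_nB\chi_0\|_2^2=\sum_n\mathbb E\|\chi_0B\chi_{-n}\|_2^2=\|B^*\|_*^2 .$$
So multiplication by a covariant family on either side is bounded for $\|\cdot\|_*$, and $\alpha_s(B)=e^{isH}Be^{-isH}$ is an isometry. Birkhoff's theorem gives
$$L^{-1}\|B1_{|x|\le L}\|_2^2\to2\|B\|_*^2\quad\text{a.s.} \tag{3}$$

Let $\mathcal D\subset\mathcal H_{\rm ac}$ be the dense set of vectors with bounded spectral density.

**Step 1: construction of $V$.** Put
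$$J=2\Pi_1P,\qquad J_t=\frac1t\int_0^t\alpha_s(J)\,ds .$$
These operators are uniformly bounded. They have finite $\|\cdot\|_*$-norm, because $J_t=J_tP$ and $\|P\|_*<\infty$.

For integers $N\geq1$ we have $J_N=N^{-1}\sum_{k=0}^{N-1}\alpha_k(J_1)$. By the mean ergodic theorem, $(J_N)$ is Cauchy for $\|\cdot\|_*$. Choose a subsequence with summable increments. Along it, almost surely, $J_N\chi_n$ converges in Hilbert–Schmidt norm for every $n$. Hence $J_N$ converges strongly to a bounded covariant $V$, and $\|J_N-V\|_*\to0$.

Since $\|\alpha_s(J_N)-J_N\|\le C|s|/N$, the operator $V$ commutes with $H$. Thus $V=VP=PVP$. It is the strong limit of the self-adjoint operators $PJ_NP$, so it is self-adjoint. It preserves $\mathcal H_{\rm ac}$.

**Step 2: $J_t\psi\to V\psi$ as $t\to\pm\infty$, for $\psi\in\mathcal H_{\rm ac}$.** Fix $\omega$ for which (3) holds for $P$ and all $J_N-V$. It suffices to treat a unit vector $\psi\in\mathcal D$. With $B=J_N-V$,
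$$\Big\|J_t-V-\frac1t\int_0^t\alpha_s(B)\,ds\Big\|\le \frac{CN}{|t|}.$$
Therefore
$$\limsup_{|t|\to\infty}\|(J_t-V)\psi\|^2\le\limsup_{|t|\to\infty}\frac1t\int_0^t\|B\psi_s\|^2ds .$$

Let $\theta$ be smooth, with $0\le\theta\le1$, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $[-1,1]$. Applying (T8) to $\theta(x/(R|t|))$ gives
$$\sup_{|s|\le|t|}\|1_{|x|>R|t|}\psi_s\|^2\le C/R+o(1).$$
Apply (T7) and (3) to the remaining part $B1_{|x|\le R|t|}$. This gives
$$\limsup_{|t|\to\infty}\|(J_t-V)\psi\|^2\le CR\|\mu_\psi\|_\infty\|J_N-V\|_*^2+C/R,$$
with $C$ independent of $N$ and $R$. Let $N\to\infty$, and then $R\to\infty$.

**Step 3: proof of (1).** Let $X_t=t^{-1}e^{itH}xe^{-itH}$. For $\psi\in\mathcal H_{\rm ac}$, put $\psi^t=(1-\theta)(x/\sqrt{|t|})\,\psi$. Then $\psi^t\to\psi$ in $\mathcal Q$ and $x\psi^t/t\to0$. By (T8) and Step 2, $X_t\psi^t\to V\psi$.

It follows that $(X_t-z)^{-1}(V-z)\psi\to\psi$ for nonreal $z$. Since $V-z$ maps $\mathcal H_{\rm ac}$ onto itself, (1) holds for resolvents. It extends to $C_0(\mathbb R)$ by approximation, and to bounded continuous $g$ by tightness.

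**Step 4: injectivity.** If $\ker V\cap\mathcal H_{\rm ac}$ is nonzero, it contains a unit vector $\psi\in\mathcal D$, since it reduces $H$. By (1), (T7) and (3), for every $\varepsilon>0$,
$$1=\lim_{t\to\infty}\frac1t\int_0^t\|1_{|x|\le\varepsilon t}P\psi_s\|^2ds\le4\pi\varepsilon\|\mu_\psi\|_\infty\|P\|_*^2 .$$
This is impossible. ∎

**Remark.** The finiteness hypothesis holds whenever the medium is insulating far from the edge, whatever the edge's slope. Suppose $\|(H-E)\psi\|\ge c\|\psi\|$ for $\psi$ supported in $|y|>R_0$, uniformly in $\omega$. Take $I$ a small interval around $E$ and $R$ large, and apply this bound to $\theta(y/R)\psi$ with $\psi\in\operatorname{Ran}P$. We get $\|\psi\|\le2\|1_{|y|\le R}\psi\|$. Hence $\|P\|_*\le2\|P1_{|y|\le R}\|_*<\infty$ by (T1).

## 4. Decay of the Green function: proof of Theorem 4(ii)

Fix a compact interval $I'\subset I$. For $E\in I'$, put
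$$r(m,n)=\|\tilde\chi_mG(E+i0)\tilde\chi_n\| .$$
Write $G=PGP+(1-P)G$. The second term is analytic across $I$. By (T4), the boundary values exist in norm for a.e. $(\omega,E)$, and
$$\sup_{m,n}\ \mathbb E\int_{I'}r(m,n)^{1/2}\,dE<\infty. \tag{4}$$
By stationarity it suffices to estimate $r(n,0)$. We treat $n\to+\infty$; the other direction is symmetric.

**Step 1: submultiplicativity.** We claim that
$$r(m,l)\le C_0\,r(m,n)\,r(n,l)\qquad\text{if } l+3\le n\le m-3. \tag{5}$$
Let $\psi=G(z)\tilde\chi_lf$. Let $\vartheta(x)$ be a smooth switch, equal to $0$ for $x\le n$ and to $1$ for $x\ge n+1$. Then $(H-z)\vartheta\psi=[H,\vartheta]\psi$, so
$$\tilde\chi_m\psi=\tilde\chi_mG(z)\chi_n[H,\vartheta]\psi .$$
By (T2), $\|[H,\vartheta]\psi\|\le C_0\|\tilde\chi_n\psi\|$. Letting $z\to E+i0$ proves (5).

**Step 2: singular spectrum gives some decay.** We show that, almost surely,
$$\frac1L\sum_{n=1}^L\int_{I'}\min\{1,r(n,0)\}\,dE\to0. \tag{6}$$
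The measure $S\mapsto\|1_S(H)\tilde\chi_0\|_2^2$ on $I$ is finite and singular. So for each $\varepsilon>0$ there is a compact null set $N\subset I$ with $\|1_{I\setminus N}(H)\tilde\chi_0\|_2<\varepsilon$. Take $f\in C_c(I)$ with $0\le f\le1$ and $f=1$ near $I'$, and split
$$G=(1-f(H))G+f(H)1_N(H)G+f(H)G1_{I\setminus N}(H).$$

At $E\in I'$, the first term is $h(H)$ with $h\in C_0(\mathbb R)$. Approximating $h$ by linear combinations of resolvents and using (T1), we get $\|\tilde\chi_nh(H)\tilde\chi_0\|\to0$.

At $E\notin N$, the second term multiplied on the right by $\tilde\chi_0$ is Hilbert–Schmidt. So its contribution to $r(n,0)$ also tends to zero.

By Cauchy–Schwarz, the average contribution of the third term over $1\le n\le L$ is at most
$$F_L(E)=CL^{-1/2}\big\|1_{|x|\le L+2}f(H)\,G(E+i0)\,1_{I\setminus N}(H)\tilde\chi_0\big\|_2 .$$
By (3), $\|1_{|x|\le L+2}f(H)\|_2=O(L^{1/2})$. Thus (T4) gives $\limsup_L\int_{I'}F_L^{1/2}\le C\varepsilon^{1/2}$. Since $\min\{1,F\}\le F^{1/2}$, this proves (6).

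**Step 3: some decay gives exponential decay.** By (6), $r(n,0)\to0$ in measure in $(\omega,E)$ along a subsequence. By (4), the integrals of $\log_+r(n,0)$ stay bounded. Hence, for every $S\subset I'$ of positive measure, $\int_S\mathbb E\log(C_0r(n,0))\,dE\to-\infty$ along that subsequence. So for a.e. $E$ there is $L\ge3$ with
$$\mathbb E\log(C_0r(L,0))<0 .$$

Fix such $E$ and $L$. For large $n$ and each $l\in[L,2L)$, apply (5) along the chain $0,l,l+L,\dots,l+jL,n$, where $L\le n-l-jL<2L$. Take logarithms and average over $l$:
$$\log r(n,0)\le\frac1L\sum_{i=L}^{n-2L}\log\big(C_0r(i+L,i)\big)+\max_{L\le l<2L}\log r(l,0)+\max_{L\le l<2L}\log\big(C_0r(n,n-l)\big).$$
For a.e. $E$, the positive part of the last term is stationary and integrable, hence $o(n)$ almost surely. Birkhoff's theorem now gives
$$\limsup_{n\to\infty} n^{-1}\log r(n,0)\le L^{-1}\mathbb E\log(C_0r(L,0))<0 .\qquad ∎$$

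## 5. The conductance

We return to the model of §1.2. Fix a bounded open interval $I$ with $\bar I\subset\Delta$. It suffices to prove Theorem 1 on each such interval.

Let $\mathcal X$ be the compact space of all configurations $\omega_{n,j}\in[-1,1]$, with the product topology and the shift $T$. Let $\Lambda_n(x)=\min\{1,\max\{0,x-n\}\}$. As a quadratic form,
$$K_n:=i[H,\Lambda_n]=\Pi_1\chi_n+\chi_n\Pi_1 .$$
Part (iii) below is the usual quantization of edge conductance. We include a proof for our setting.

**Lemma 6.**

*(i) For $f\in C_c^\infty(\Delta)$, the maps $\omega\mapsto\chi_0f(H_\omega)$ and $\omega\mapsto\chi_0\Pi f(H_\omega)$ are continuous from $\mathcal X$ to the Hilbert–Schmidt operators.*

*(ii) There is a weight $w(y)\ge1$, tending to infinity as $|y|\to\infty$, with $\sup_{\omega,n}\|w\chi_nP\|_2<\infty$.*

*(iii) The operator $PK_0P$ is trace class, and for all $\omega$ and all Borel sets $S\subset I$,*
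$$\operatorname{Tr}\big(1_S(H)P_{\rm ac}\,PK_0P\big)=\frac{\nu|S|}{2\pi}. \tag{7}$$

*Proof.* (i) At $\omega=0$,
$$\|\chi_0f(H_0)\|_2^2=\frac1{2\pi}\int\operatorname{Tr}|f(H_0(k))|^2\,dk<\infty .$$
The Helffer–Sjöstrand formula, the resolvent identity and (T1) give
$$\|\chi_0(f(H_\omega)-f(H_{\omega'}))\|_2\le C_f\sum_n(1+n^2)^{-1}\|\chi_n(H_\omega-H_{\omega'})\| .$$
Here we used that $H_\omega-H_{\omega'}$ is a potential supported in a fixed bounded range of $y$. This proves the first assertion. The second follows by applying (T2) to differences, since $\tilde\chi_0\Pi^2f(H_\omega)$ is continuous by the first.

(ii) Take $f=1$ on $I$. By (i), the operators $\chi_0f(H_\omega)$ form a compact set in Hilbert–Schmidt norm. So there are $R_i\to\infty$ with $\sup_\omega\|1_{|y|>R_i}\chi_0P\|_2\le2^{-i}$. Put $w=1+\sum_i1_{|y|>R_i}$.

(iii) The trace-class property follows from (i). For real $f\in C_c^\infty(I)$, the function $\sigma(\omega)=\operatorname{Tr}f(H)K_0f(H)$ is continuous on $\mathcal X$. It is shift invariant, because
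$$f(H)(K_0-K_1)f(H)=i\big[HP,\ f(H)(\Lambda_0-\Lambda_1)f(H)\big]$$
is the commutator of a bounded operator and a trace-class operator. The shift has a dense orbit, so $\sigma$ is constant. At $\omega=0$, Floquet theory gives
$$\sigma(0)=\frac1{2\pi}\int\operatorname{Tr}\big(\partial_kH_0(k)\,f(H_0(k))^2\big)dk=\frac{\nu}{2\pi}\int f^2\,dE .$$
So the signed measure $S\mapsto\operatorname{Tr}(1_S(H)PK_0P)$ equals $\nu|S|/2\pi$. Removing from $S$ a null set that carries the singular spectrum gives (7). ∎

In particular, Theorem 4 applies to our model.

## 6. One velocity at each energy: proof of Theorem 1(a), (c)

**Lemma 7.** *Almost surely the following holds. If $\varphi,\psi\in\mathcal D$ lie in spectral subspaces of $V$ for disjoint sets, then*
$$\int_{\mathbb R}\langle\varphi_t,u_{n,j}\psi_t\rangle\,dt=0\qquad\text{for all }n,j .$$

*Proof.* Fix $u=u_{n,j}$, and let $D'$ be the corresponding translate of $D$. By Fubini's theorem and the absence of atoms, for a.e. $\omega$ there are nonzero numbers $\lambda\to0$ such that Theorem 4(i) holds both for $H=H_\omega$ and for $H'=H+\lambda u$.

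Let $V'$ be the velocity of $H'$, and $\Omega_\pm$ the wave operators in (T5). For $\eta\in\mathcal H_{\rm ac}$, (1) gives
$$g(V')\Omega_\pm\eta=\lim_{t\to\pm\infty}e^{itH'}g(x/t)e^{-itH}\eta=\Omega_\pm g(V)\eta .$$
The same $V$ and $V'$ occur for both signs. Hence both $\Omega_+\varphi$ and $\Omega_-\varphi$ are orthogonal to $\Omega_-\psi$.

Put $\psi'_t=e^{-itH'}\Omega_-\psi$. For $\eta\in\mathcal D$,
$$\frac{d}{dt}\langle\eta_t,\psi'_t\rangle=-i\lambda\langle\eta_t,u\psi'_t\rangle,\qquad \lim_{t\to\pm\infty}\langle\eta_t,\psi'_t\rangle=\langle\Omega_\pm\eta,\Omega_-\psi\rangle. \tag{8}$$
Wave operators preserve spectral densities. So by (T1) and (T7), $1_{D'}\eta_t$ and $1_{D'}\psi'_t$ are bounded in $L^2(dt;L^2)$, uniformly in $\lambda$.

Taking $\eta=\varphi$ in (8) and integrating over $\mathbb R$ gives
$$\int\langle\varphi_t,u\psi'_t\rangle\,dt=0. \tag{9}$$
Taking $\eta=\psi$ and integrating over $(-\infty,0]$ gives $\langle\psi,\Omega_-\psi\rangle=\|\psi\|^2+O(\lambda)$. Hence $\Omega_-\psi\to\psi$ as $\lambda\to0$.

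Thus $1_{D'}\psi'_t\to1_{D'}\psi_t$ for each $t$, and therefore weakly in $L^2(dt;L^2)$. Pass to the limit in (9). ∎

### Passing to fixed energy

For $\psi\in\mathcal D$, Lemma 6 and (T7) show that $t\mapsto\theta(x)\psi_t$ lies in $L^2(\mathbb R;\mathcal Q)$ for each $\theta\in C_c^\infty$. Define
$$\hat\psi(E)=(2\pi)^{-1/2}\int e^{itE}\psi_t\,dt$$
as a Fourier–Plancherel transform, locally in $x$.

For a.e. $E$, this is an admissible solution of $H\hat\psi(E)=E\hat\psi(E)$. For a test function $\eta$, $\langle\eta,\hat\psi(E)\rangle$ is $\sqrt{2\pi}$ times the density of $S\mapsto\langle\eta,1_S(H)\psi\rangle$. So replacing $\psi$ by $1_S(H)\psi$ multiplies $\hat\psi$ by $1_S$. Plancherel's theorem, (T7) and Lemma 6(ii) give
$$\sup_n\int\|w\chi_n\hat\psi(E)\|^2\,dE<\infty. \tag{10}$$

Since $V$ is injective, (1) shows that $\langle\psi_t,\Lambda_n\psi_t\rangle$ tends to $\langle\psi,1_{\pm V>0}\psi\rangle$ as $t\to\pm\infty$. By (T8),
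$$\int\langle\psi_t,K_n\psi_t\rangle\,dt=\langle\psi,\operatorname{sgn}(V)\psi\rangle. \tag{11}$$

Suppose $\psi$ lies in the positive or the negative subspace of $V$. Apply (11) to $1_S(H)\psi$ for all $S$, and use Plancherel's theorem and (T2). For a.e. $E$ and all $n$,
$$\mu_\psi(E)=2\big|\operatorname{Re}\langle\chi_n\hat\psi(E),\Pi_1\hat\psi(E)\rangle\big|\le C\|\tilde\chi_n\hat\psi(E)\|^2. \tag{12}$$
So a solution carrying flux cannot be small anywhere along the edge.

**Lemma 8.** *Assume (M). Almost surely the following holds. Let $\varphi,\psi\in\mathcal D$ lie in spectral subspaces of $V$ for two disjoint intervals not containing $0$. If $A=0$, assume also that $\varphi=\bar\psi$. Then $\mu_\varphi\mu_\psi=0$ a.e.*

*Proof.* Apply Lemma 7 to $\varphi$ and $1_S(H)\psi$ for all $S$. For a.e. $E$,
$$\int u_{n,j}\,\overline{\hat\varphi(E)}\,\hat\psi(E)=0\qquad\text{for all }n,j. \tag{13}$$

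The configuration $0$ lies in the support of the probability measure. So almost surely there are $n_k$ with $T^{n_k}\omega\to0$. By (10) and Fatou's lemma, for a.e. $E$,
$$\liminf_{k\to\infty}\sum_l\frac{\|w\chi_{n_k+l}\hat\varphi(E)\|^2+\|w\chi_{n_k+l}\hat\psi(E)\|^2}{1+l^2}<\infty .$$

If the lemma fails, we can choose a regular $E$ with $\mu_\varphi(E)\mu_\psi(E)>0$ at which this bound, (12), (13) and (M) all hold. Translate the two solutions by $n_k$. By (T2), local compactness and the weight $w$, a subsequence of the translates converges in $L^2$ of every strip $[l,l+1)\times Y$.

The limits $\varphi_*,\psi_*$ are admissible solutions of the clean equation at energy $E$, with
$$\|\chi_l\varphi_*\|+\|\chi_l\psi_*\|\le C(1+|l|).$$
They are nonzero by (12), and they satisfy (13). If $A=0$, then $\hat\varphi(E)=\overline{\hat\psi(E)}$, so $\varphi_*=\overline{\psi_*}$.

Finally, both limits belong to $\mathcal M(E)$. Indeed, the Floquet transform of a polynomially bounded solution is a distribution in $k$ annihilated by $H_0(k)-E$. Since $E$ is regular, $(H_0(k)-E)^{-1}$ has only simple poles on the real axis, at the $k_a$. So this distribution is a finite sum of Dirac masses with coefficients in $\ker(H_0(k_a)-E)$.

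The pair $\varphi_*,\psi_*$ contradicts (M). ∎

### The case $A=0$

Complex conjugation reverses time, so by (1) it anticommutes with $V$. It also preserves spectral densities. If $\psi\in\mathcal D$ lies in the positive or negative subspace of $V$, Lemma 8 with $\varphi=\bar\psi$ gives $\psi=0$. Hence $\mathcal H_{\rm ac}=\{0\}$, and (7) gives $\nu=0$. This proves (a) in this case.

### The remaining case

For each $a\in\mathbb R$, Lemma 8 shows that vectors in $\operatorname{Ran}1_{V>a}$ and in $\operatorname{Ran}1_{V\le a}$ have mutually singular spectral measures for $H$. So on $\mathcal H_{\rm ac}$, each $1_{V>a}$ is a spectral projection of $H$. Consequently
$$V=v_\omega(H)\quad\text{on }\mathcal H_{\rm ac}$$
for a Borel function $v_\omega$.

**Counting channels.** Let $m(E)$ be the a.c. multiplicity. Identify $\mathcal H_{\rm ac}$ with $\bigoplus_{i\ge1}L^2(S_i)$, where $S_i=\{E\in I:m(E)\ge i\}$. For $S\subset I$, let $e^i$ be the vector equal to $1_{S\cap S_i}$ in the $i$-th summand and $0$ in the others.

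For any trace-class operator $K$,
$$\operatorname{Tr}\big(1_S(H)P_{\rm ac}K\big)=\frac1{2\pi}\sum_i\int\langle e^i_t,Ke^i_t\rangle\,dt .$$
For rank-one $K$ this is Plancherel's theorem, and the general case follows by summation. Take $K=PK_0P$. By (7) and (11),
$$\nu|S|=\int_Sm(E)\operatorname{sgn}v_\omega(E)\,dE\qquad\text{for all }S\subset I .$$
Injectivity of $V$ gives $v_\omega\ne0$ a.e. where $m>0$. Hence $m=|\nu|$ a.e., which proves (a).

**Computing the velocity.** Let $\nu\ne0$, so that $v_\omega$ is determined a.e. on $I$. Fix an orthonormal basis $(f_i)$ of $L^2(\mathcal O)$. Then $v_\omega$ is the Radon–Nikodym derivative of
$$S\mapsto\sum_i2^{-i}\langle f_i,V1_S(H)P_{\rm ac}f_i\rangle$$
with respect to the same measure with $V$ omitted. It can therefore be chosen jointly measurable in $(\omega,E)$. Covariance gives $v_{T\omega}=v_\omega$ a.e., so by ergodicity $v_\omega=v$ is nonrandom.

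Let $B=1_S(H)P_{\rm ac}$. Cyclicity of the trace and the identity $\langle B_1^*,B_2^*\rangle_*=\langle B_2,B_1\rangle_*$ give
$$\mathbb E\operatorname{Tr}(BK_0B)=\operatorname{Re}\langle B,JB\rangle_* .$$
The isometries $\alpha_s$ fix $B$, so $\langle B,JB\rangle_*=\langle B,J_NB\rangle_*$. Let $N\to\infty$ and use (7):
$$\frac{\nu|S|}{2\pi}=\langle B,VB\rangle_*=\int_Sv(E)\rho(E)\,dE .$$
Thus $v\rho=\nu/2\pi$ a.e., and (c) follows from (1). ∎

## 7. Localization: proof of Theorem 1(b)

Let $\nu=0$. By (a), there is almost surely no a.c. spectrum in $I$.

For almost every value of the variables other than $\omega_{0,1}$, we can fix $\omega_{0,1}$ so that the resulting operator $H$ satisfies the conclusion of Theorem 4(ii) at all $E\in I$ outside a null set $S$. Enlarge $S$ to contain the eigenvalues of $H$.

Put $W=\lambda u_1$ and $H'=H+W$. For almost every new value of $\omega_{0,1}$, the operator $H'$ has no a.c. spectrum in $I$, and $1_S(H')=0$ by (2). It suffices to prove (b) for these $H'$.

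Let $\Gamma(z)=1_DG(z)1_D$ act on $L^2(D)$. The resolvent identity gives
$$(1+\Gamma(z)W)\,1_D(H'-z)^{-1}1_D=\Gamma(z). \tag{14}$$
Consider $E\in I\setminus S$. If $1+\Gamma(E+i0)W$ is invertible, then $1_D(H'-z)^{-1}1_D$ has a finite boundary value at $E$. These energies carry no singular spectral measure of any vector in $L^2(D)$.

Otherwise, by compactness, there is $f\ne0$ with $f=-\Gamma(E+i0)Wf$. Define
$$\varphi=-G(E+i0)Wf,$$
taking the limit on each strip. This function equals $f$ on $D$ and decays exponentially in $x$. By (T2) it lies in $\mathcal Q$, and it solves $H'\varphi=E\varphi$. So $E$ is an eigenvalue of $H'$.

Hence, on $I$, the spectral measures of vectors in $L^2(D)$ are carried by the countable set of eigenvalues. By Lemma 5, $H'$ has no continuous spectrum in $I$.

Finally, let $H'\varphi=E\varphi$ with $0\ne\varphi\in L^2$ and $E\in I$. Then $E\notin S$, and
$$\varphi=-G(E+i\varepsilon)W\varphi-i\varepsilon G(E+i\varepsilon)\varphi .$$
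The last term tends to $0$ as $\varepsilon\downarrow0$, because $E$ is not an eigenvalue of $H$. Thus $\varphi=-G(E+i0)W\varphi$, which decays exponentially. ∎

## 8. No singular spectrum: proof of Theorem 1(d)

The idea is that a bound state embedded among propagating states is destroyed by some perturbation, because of (C). So it cannot occur along a typical one-parameter family.

Fix typical values of the variables with $n\ne0$. Write
$$H_\omega=H^\flat+W(\xi),\qquad \xi_j=\omega_{0,j},\qquad W(\xi)=\sum_j\xi_ju_j .$$
By (a) and (T5), $H^\flat$ has a.c. multiplicity $|\nu|\ge1$ a.e. on $I$.

For a.e. $E\in I$, the compact operator $\Gamma=1_D(H^\flat-E-i0)^{-1}1_D$ exists, and $\operatorname{Im}\Gamma\ge0$. Moreover $\operatorname{Im}\Gamma\ne0$ for a.e. $E$. Indeed, if it vanished on a set $S$ of positive measure, then $1_D1_S(H^\flat)P_{\rm ac}(H^\flat)=0$, contrary to Lemma 5.

Fix such an $E$ and a nonzero $\psi\in\operatorname{Ran}\operatorname{Im}\Gamma$. For $f\in L^2(D)$,
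$$(H^\flat-E)\Gamma f=f=(H^\flat-E)\Gamma^*f\quad\text{in }D.$$
Hence $(H^\flat-E)\psi=0$ in $D$. Define
$$Z(\xi)=\ker(1+\Gamma W(\xi)),\qquad F_d=\{\xi\in[-1,1]^{\mathbb N}:\dim Z(\xi)\ge d\}.$$
Since $\Gamma$ is compact, $Z(\xi)$ is finite dimensional and $F_d$ is closed. Write $e_j$ for the coordinate vectors.

**Lemma 9.** *If $d=\dim Z(\xi)\ge1$, then for some $j\ge2$ the point $\xi$ is isolated in $F_d\cap(\xi+\mathbb Re_1+\mathbb Re_j)$.*

*Proof.* Write $W=W(\xi)$ and $Z=Z(\xi)$.

*A scattering solution exists.* If $h=-W\Gamma^*h$, then $\langle\Gamma^*h,h\rangle$ is real. Since $\operatorname{Im}\Gamma\geq0$, this gives $(\operatorname{Im}\Gamma)h=0$, and so $h\perp\psi$. By the Fredholm alternative there is $\psi_0$ with
$$(1+\Gamma W)\psi_0=\psi .$$
Clearly $\psi_0\neq0$. Both $\psi_0$ and the elements of $Z$ are annihilated by $H^\flat+W-E$ in $D$. By (T3), the form $\langle\cdot,u_1\cdot\rangle$ is positive definite on $Z$. Subtracting an element of $Z$ from $\psi_0$, we may assume
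$$\langle\psi_0,u_1\varphi\rangle=0\qquad\text{for all }\varphi\in Z. \tag{15}$$

*An identity.* Let $\varphi'\in Z(\xi')$ and $W'=W(\xi')$. The number $\langle W'\varphi',\varphi'\rangle=-\langle W'\varphi',\Gamma W'\varphi'\rangle$ is real, so $(\operatorname{Im}\Gamma)W'\varphi'=0$. Therefore $W'\varphi'\perp\psi$ and $\Gamma^*W'\varphi'=-\varphi'$.

Any $\eta\in Z+\mathbb C\psi_0$ satisfies $\eta=c\psi-\Gamma W\eta$ for some constant $c$. Hence $\langle\eta,W'\varphi'\rangle=\langle W\eta,\varphi'\rangle$, that is,
$$\langle\eta,(W'-W)\varphi'\rangle=0. \tag{16}$$

*Conclusion.* Suppose the lemma fails, and fix $j\ge2$. There are points $\xi^k=\xi+a_ke_1+b_ke_j\in F_d\setminus\{\xi\}$ tending to $\xi$. Choose $d$ orthonormal vectors in each $Z(\xi^k)$. By compactness of $\Gamma$, along a subsequence they converge to an orthonormal basis of $Z$. We may also assume that $(a_k,b_k)/|(a_k,b_k)|$ converges to a unit vector $(a,b)$. By (16),
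$$\langle\eta,(au_1+bu_j)\varphi\rangle=0\qquad\text{for all }\eta\in Z+\mathbb C\psi_0,\ \varphi\in Z .$$
Taking $\eta=\varphi\ne0$ shows that $b\ne0$. Taking $\eta=\psi_0$ and using (15) then gives $\langle\psi_0,u_j\varphi\rangle=0$.

This holds for every $j$ and every $\varphi\in Z$. By (C), $\overline{\psi_0}\varphi=0$ on $D_0$. For $\varphi\ne0$, this contradicts (T3). ∎

Let $X_{j,d}$ be the set of $\xi\in F_d$ that are isolated in $F_d\cap(\xi+\mathbb Re_1+\mathbb Re_j)$. This set is Borel, since $F_d$ is closed. Its projection along $e_1$ is therefore analytic, hence measurable.

The set $X_{j,d}$ meets each plane parallel to $e_1,e_j$ in a countable set. So its projection meets each line parallel to $e_j$ in a countable set, and has probability zero. By Lemma 9, for almost every $(\xi_j)_{j\ge2}$,
$$Z(\xi)=\{0\}\quad\text{for all }\xi_1\in[-1,1]. \tag{17}$$

We have proved this for a.e. $E\in I$. Failure of (17) is a closed condition on the pair $(\Gamma,(\xi_j)_{j\ge2})$, so Fubini's theorem applies. For almost every $(\xi_j)_{j\ge2}$, (17) therefore holds for all $E\in I$ outside a null set $S$ that does not depend on $\xi_1$.

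Apply (14) with $H^\flat$ in place of $H$. On $I$, the singular spectral measures of vectors in $L^2(D)$ are carried by $S$, for every $\xi_1$. By (2), $1_S(H_\omega)=0$ for a.e. $\xi_1$. Lemma 5 now shows that $H_\omega$ has no singular spectrum in $I$. ∎

## 9. Proofs of Proposition 2 and Corollary 3

**Proof of Proposition 2.** Under (C), a pair violating (M) would satisfy $\bar\varphi\psi=0$ on $D_0$. This contradicts (T3).

For conditions 2 and 3, we use local analyticity of the $k_a$. After discarding countably many energies, any integer relation among the $k_a(E)$ modulo $2\pi$ holds identically near $E$. It can therefore be differentiated.

Let $\varphi=\sum\alpha_a\varphi_a$ and $\psi=\sum\beta_b\varphi_b$ be nonzero. Then
$$\int u_{n,1}\bar\varphi\psi=\sum_{a,b}\bar\alpha_a\beta_b\,e^{in(k_b-k_a)}\int u_1\bar\varphi_a\varphi_b .$$
Choose $a$ minimizing $k_a'$ subject to $\alpha_a\ne0$, and $b$ maximizing $k_b'$ subject to $\beta_b\ne0$. No other contributing pair has the same value of $k_b'-k_a'$. So the frequency $k_b-k_a$ occurs exactly once modulo $2\pi$. Its coefficient is nonzero, by condition 2 if $a\ne b$ and by (T3) if $a=b$. Thus the sum cannot vanish for all $n$.

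Under condition 3 we have $\varphi=\bar\psi$, and the frequencies are $k_a+k_b$. Choose $b$ as before. The frequency $2k_b$ occurs exactly once, with coefficient $\beta_b^2\int u_1\varphi_b^2\ne0$. ∎

**Proof of Corollary 3.** Rescale $u$ so that $|\omega_n|\le1$, and take $\Delta=\mathbb R$. The clean modes are
$$e^{\pm i\kappa_mx}\sin(m\pi y/\ell),\qquad \kappa_m=\big(E-(m\pi/\ell)^2\big)^{1/2}>0 .$$
So $\nu=0$, and the derivatives $\pm1/(2\kappa_m)$ are distinct. The function
$$\kappa\mapsto\iint u(x,y)\sin^2(m\pi y/\ell)\,e^{2i\kappa x}\,dx\,dy$$
is entire and positive at $\kappa=0$, so its zeros are isolated. Hence condition 3 of Proposition 2 holds, and Theorem 1(b) applies. ∎
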